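\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\providecommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Var}{Var}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheoremstyle{head}{}{}{\bfseries}{}{}{}{.5em}{}
\theoremstyle{head}
\newtheorem{heading}[theorem]{}

\begin{document}

{\bf\large Reflection groups of quaternionic Lorentzian lattices up to dimension 33}
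\par\vspace{.5cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\small Abstract: We prove that the full automorphism group of the quaternionic Lorentzian Leech lattice $3E_8\oplus H$ is generated by nine reflections and by no fewer. We then prove that the automorphism group of $NE_8\oplus H$ is generated by reflections for every $N\le 16$. This gives finite covolume reflection groups on quaternionic hyperbolic space in every dimension from 7 to 33; the largest dimension known before was 7. Above dimension 7 the covering radius of the Leech lattice is replaced by a second moment estimate from Siegel's formula, combined with the spectral gap of $Sp(n,1)$.\\
{\it keywords:} quaternionic hyperbolic reflection group, Hurwitz lattice, Leech lattice, Siegel formula, property (T).}

\section{Introduction}

Let $\cH$ be the ring of Hurwitz integers. Regard the root lattice $E_8$ and the Leech lattice $\Lambda$ as Hermitian $\cH$-lattices, let $H$ be the hyperbolic cell, and put $L_N=NE_8\oplus H$. The group $\Aut(L_N)$ acts with finite covolume on the quaternionic hyperbolic space $\HH H^{2N+1}$. We write $R(L_N)$ for the subgroup generated by reflections. The quaternionic Lorentzian Leech lattice is $L=L_3\cong\Lambda\oplus H$.

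Allcock constructed finite covolume quaternionic reflection groups in \cite{A1,A2}. The largest is $R(L)$, acting on $\HH H^7$, and to our knowledge no example in higher dimension has been found since. See \cite{Be} for the dimension problem in the complex case and \cite{BM} for a recent account of the examples. Basak \cite{B1} proved that $R(L)$ is generated by the order 4 reflections in 14 roots, and in fact by those in 10 roots forming an $M_{444}$ diagram. The equality $R(L)=\Aut(L)$ is announced in the abstract of \cite{B1}, but Remark 3 of that article leaves it unproved. Its analog over the Eisenstein integers is known \cite{B2,A3}, and so is a minimal generating set in that case \cite{B3}.

There are two main results. The first (Theorem \ref{nine}) is that \emph{$\Aut(L)$ is generated by nine reflections, and not by eight}. The second (Theorem \ref{main}) is that
\[
R(L_N)=\Aut(L_N)\qquad\text{for all } 0\le N\le 16 .
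\]
Together with the stabilizers of roots, this gives finite covolume reflection groups on $\HH H^n$ for all $7\le n\le 33$. We do not decide what happens for $N>16$.

For $N\le3$ we use the height reduction of Conway \cite{Co} and Allcock \cite{A2}. It needs a definite lattice of covering radius at most $\sqrt2$, so a different method is required for larger $N$. We fix vectors one at a time, and show that the reflections fixing the earlier vectors are transitive on the choices for the next one. Two choices with one particular inner product differ by a product of reflections. Siegel's formula lets us pass from one inner product to a larger one, at the cost of a small proportion of exceptional pairs. When most pairs at a moderate distance are equivalent, Kostant's spectral gap forces all pairs to be equivalent. This last step is in the spirit of Corlette's gap theorem \cite{Cor} and of the use of property (T) by Lyons and Schramm to merge percolation clusters \cite{LS}.

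\section{Preliminaries}

\begin{heading}Notation\end{heading}
We follow \cite{B1}, except that definite lattices are \emph{positive} definite here.
\begin{tabbing}
XXXXXXX\=\kill
$\HH$, $\cH^*$ \> the real quaternions, the 24 units of $\cH$\\
$Q_8$ \> the group $\{\pm1,\pm i,\pm j,\pm k\}$\\
$p$, $\pp$ \> $1-i$ and the two sided ideal it generates\\
$\im\pp$ \> the imaginary elements of $\pp$, a copy of $D_3$\\
$\epsilon$ \> the unit $(1+j)(1+i)^{-1}=(1-i+j+k)/2$\\
$\ell$ \> a rational prime; a subscript $\ell$ on a lattice denotes completion
\end{tabbing}
We have $\pp^2=2\cH$ and $\cH/\pp=\FF_4$, and $Q_8$ is the group of units congruent to $1$ modulo $\pp$. As a lattice $\pp$ is $D_4$. It has covolume 2, covering radius 1 and dual $\cH$.

\begin{heading}Lattices over Hurwitz integers\end{heading}
A lattice $K$ is a free right $\cH$-module with a Hermitian form, linear in the second variable, with values in $\pp$. All norms $\ip xx$ are then even. We call $K$ \emph{modular} if every linear map $K\to\pp$ has the form $\ip x{\cdot}$. Equivalently, the real form $\re\ip{\,}{\,}$ is unimodular. A modular sublattice is an orthogonal summand. The lattices $E_8$, $\Lambda$, $H$ are modular, and $L_N$ is the only modular lattice of signature $(2N+1,1)$ \cite{Sh}.

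We use the same terms over $\cH_\ell$. For odd $\ell$ we have $\cH_\ell\cong M_2(\ZZ_\ell)$. A modular lattice of rank $c$ then corresponds to a unimodular symplectic $\ZZ_\ell$-lattice of rank $2c$. A vector $x$ corresponds to a pair of vectors, and $\ip xx/2$ to their symplectic product. For $\ell=2$, the form $(x,y)=p^{-1}\ip xy \bmod\pp$ on $K/K\pp$ is $\FF_4$-bilinear and alternating, and it is nondegenerate exactly when $K$ is modular. So for every $\ell$, each vector of a modular $\cH_\ell$-lattice of rank at least 2 lies in a modular sublattice of rank 2.

\begin{heading}Quaternionic reflections\end{heading}
A \emph{root} is a vector of norm 2. The reflections of a modular lattice are the maps
\[
\phi_r^\mu(x)=x-r(1-\mu)\ip rx/2,\qquad r\text{ a root},\quad 1\ne\mu\in Q_8 .
\]
They generate the normal subgroup $R(K)$ of $\Aut(K)$. Two roots with $\abs{\ip r{r'}}^2=2$ span a copy of $E_8$.

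\begin{lemma}\label{e8}
The reflections in two such roots generate $\Aut(E_8)$, and this group is transitive on the roots of $E_8$.
\end{lemma}
\begin{proof}
Write $E_8=\{(x_1,x_2)\in\cH^2:x_1\equiv x_2\bmod\pp\}$ and take the roots $(p,0)$ and $(1,1)$. The order 2 reflection in $(1,1)$ exchanges the coordinates up to sign, so the group generated contains $Q_8\times Q_8$. The latter has three orbits on the roots with unit coordinates, indexed by $\FF_4^*$. Every other root is equivalent to some $(\pi,0)$ with $\abs\pi^2=2$. The image of $(\pi,0)$ under $\phi^\mu_{(1,1)}$ has first coordinate $(1+\mu)\pi/2$, which runs through $\FF_4^*$ for $\mu=i,j,k$. This proves transitivity. The stabilizer of $(p,0)$ in $\Aut(E_8)$ is $1\times Q_8$.
\end{proof}

\begin{heading}Frames\label{frames}\end{heading}
A \emph{frame} is a tuple $F$ of vectors of $L_N$ that extends to a basis. This is a local condition. Since $L_N$ is modular, the inner products of a vector with the members of a frame can be prescribed arbitrarily in $\pp$. Assume that $F$ has nonsingular Gram matrix. Let $F^\perp$ be its orthogonal complement in $L_N$, and let $x^\perp$ be the projection of $x$ to $F^\perp\otimes\QQ$. Let $\Gamma_F$ be the pointwise stabilizer of $F$, and $R_F$ the normal subgroup generated by the reflections in the roots of $F^\perp$.

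The real forms of $F^\perp$ and of the span of $F$ have the same covolume
\[
V_F=\prod\nolimits_s \nu_s^2/2,
\]
where the $\nu_s$ are the norms of the Gram--Schmidt vectors of $F$. Let $c_\ell(F)$ be the largest rank of a modular sublattice of $F^\perp_\ell$, and put $c(F)=\min_\ell c_\ell(F)$. Then
\begin{equation}\label{crank}
c_\ell(F,x)\ge c_\ell(F)-2,\qquad c_\ell(F)\ge\rk F^\perp-v_\ell(V_F).
\end{equation}
For the first inequality, put the projection of $x$ to a modular sublattice inside a modular summand of rank 2. For the second, split off a maximal modular sublattice. What remains has all inner products in $2\cH_2$ if $\ell=2$. For odd $\ell$ it has an orthogonal basis with norms divisible by $\ell$.

Two frames with the same Gram matrix are conjugate over $\QQ$ and over $\RR$, by Witt's theorem. They are also conjugate over each $\ZZ_\ell$. Indeed, an isometry between direct summands of a unimodular quadratic space over a semiperfect ring extends to the whole space \cite{F}. At $\ell=2$ apply this to the even unimodular skew-Hermitian form $(i+j)^{-1}\ip{\,}{\,}$, with the maximal form parameter.

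Let $G_F$ be the unitary group of $F^\perp\otimes\QQ$, a simply connected group. Let $K_F\subset G_F(\Ad_f)$ be the stabilizer of $L_N$. If $F^\perp$ is indefinite then $G_F(\Ad_f)=G_F(\QQ)K_F$, by strong approximation \cite[Theorem 7.12]{PR}.

Now let $W$ be a positive definite frame and $F$ a frame extending it. By the last two paragraphs, the $\Gamma_W$-orbits of frames that extend $W$ and have the Gram matrix of $F$ correspond to $G_F(\QQ)\backslash G_F(\Ad_f)/K_F$. If $F^\perp$ is indefinite there is one orbit. If $F^\perp$ is definite there are finitely many, and Haar measure weights each orbit by the inverse order of its stabilizer. A \emph{random} frame is chosen with these weights.

\section{Generators for the automorphism group of $L$}

\begin{heading}The Heisenberg group\end{heading}
Let $K$ be a definite lattice. We write the vectors of $K\oplus H$ as $(l;\alpha,\omega)$ with $l\in K$, $\alpha\in\cH$, $\omega\in\pp$, and inner product $\ip l{l'}+\bar\alpha\omega'+\bar\omega\alpha'$. Put $e=(0;0,1)$, a vector of $H\otimes\QQ$. The Heisenberg group $\TT$ consists of the translations
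\[
T_{\lambda,z}(l;\alpha,\omega)=(l+\lambda\alpha;\ \alpha,\ \omega-\ip\lambda l+z\alpha),\qquad \lambda\in K,\ z\in\pp,\ \re z=-\abs\lambda^2/2 .
\]
It is transitive on the roots $(\lambda;1,*)$. For $u\in\cH^*$ let $S_u(l;\alpha,\omega)=(l;u\alpha,u\omega)$. Then $S_uT_{\lambda,z}S_u^{-1}=T_{\lambda\bar u,uz\bar u}$. The stabilizer of the line $e\HH$ is generated by $\TT$, the $S_u$ and $\Aut(K)$. The next two lemmas are variants of arguments in \cite[\S6]{A2} and \cite[\S4]{B1}.

\begin{lemma}\label{heis}
$R(H)$ contains all $T_{0,z}$ and all $S_u$. If $K$ is modular, then $R(K\oplus H)$ contains $\TT$.
\end{lemma}
\begin{proof}
For $\mu=i,j$, the $\mu$-reflection in $r_\mu=(0;1,1+\mu)$ sends $e(1+\mu)$ to $(0;-1,0)$. So
\begin{equation}\label{seps}
(\phi^j_{r_j})^{-1}\phi^i_{r_i}=S_\epsilon T_{0,z_0}\quad\text{for some }z_0 .
\end{equation}
By normality $R(H)$ contains the commutators $T_{0,\epsilon z\bar\epsilon-z}$. For $z=j+k$ the quaternion $\epsilon z\bar\epsilon-z$ has norm 2, and its $\cH^*$-conjugates span $\im\pp$. So $R(H)$ contains every $T_{0,z}$, and hence $S_\epsilon$. The conjugates of $\epsilon$ generate $\cH^*$. Finally, the commutator of $S_\epsilon$ and $T_{\lambda,z}$ is a translation by $\lambda(\bar\epsilon-1)$, and $\bar\epsilon-1$ is a unit.
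\end{proof}

\begin{lemma}\label{reduce}
Suppose $K$ has covering radius at most $\sqrt2$. Let $x=(l;\alpha,\omega)\in(K\oplus H)\otimes\RR$ satisfy $0\le\ip xx<2\abs\alpha^2$. Then a reflection in some root $(\lambda;1,*)$ decreases $\abs\alpha$, unless $x$ has norm zero and is orthogonal to a root.
\end{lemma}
\begin{proof}
Scale $x$ so that $\alpha=1$, and write $\ip xx=2s$ with $0\le s<1$. For $r=(\lambda;1,*)$ we have $\re\ip rx=1+s-\abs{l-\lambda}^2/2$. The middle coordinate of $\phi^i_r(x)$ has norm
\[
\tfrac12\bigl(s-\abs{l-\lambda}^2/2\bigr)^2+\tfrac12\abs{i-\im\ip rx}^2 .
\]
Choose $\lambda$ with $\abs{l-\lambda}^2\le2$. The last coordinate of $r$ can be changed by any element of $\im\pp$. This lattice has covering radius 1, with deep holes $i+\im\pp$. So the norm can be made less than 1, unless $s=0$, $\abs{l-\lambda}^2=2$ and $\im\ip rx\in\im\pp$. In that case some choice of $r$ has $\ip rx=0$.
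\end{proof}

\begin{proposition}\label{base}
$R(L_N)=\Aut(L_N)$ for $N\le3$.
\end{proposition}
\begin{proof}
Let $\gamma\in\Aut(L_N)$. We multiply $\gamma$ by elements of $R(L_N)$ until it is trivial. If $N=0$, Lemma \ref{reduce} makes $\gamma$ fix $e\HH$, and Lemma \ref{heis} finishes the proof.

Let $N=1$ or $2$, so that $NE_8$ has covering radius $\sqrt N$. By Lemma \ref{reduce} every root is equivalent to one with $\abs\alpha\le1$. If $\alpha=0$, an $i$-reflection in a root $(\lambda;1,*)$ having inner product $p$ with it makes $\alpha$ a unit. So $R(L_N)$ is transitive on roots, by Lemma \ref{heis}.

Take roots $r,r'$ in the last copy $E$ of $E_8$ with $\ip r{r'}=p$. We may assume $\gamma r=r$. The vector $\gamma r'-rp/2$ is orthogonal to $r$ and has norm 1. The complement of $r$ in $NE_8$ has real form $(N-1)E_8\oplus D_4$, again of covering radius $\sqrt N$. So reflections fixing $r$ bring $\gamma r'$ to the form $(\lambda;0,\omega)$. Here $\lambda$ is a root with $\ip r\lambda=p$, so $r,\lambda$ is a basis of $E$. A translation fixing $r$ makes $\omega=0$. By Lemma \ref{e8} we can now make $\gamma$ fix $E$ pointwise. Then $\gamma\in\Aut(L_{N-1})$ and induction applies.

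For $N=3$ write $L=\Lambda\oplus H$. The Leech lattice has covering radius $\sqrt2$ \cite[Ch.~23]{CS}, and no root is orthogonal to $\gamma e$. So the two lemmas give $\Aut(L)=R(L)\Aut(\Lambda)$. The group $\Aut(\Lambda)$ is the quasisimple group $2\cdot G_2(4)$, of order $503193600$ \cite{Wi}. There are only $16773120$ vectors of norm 6. So some $g\ne\pm1$ in $\Aut(\Lambda)$ fixes a vector $\lambda$ of norm 6. Then $g$ fixes the roots $(0;1,1+i)$ and $(\lambda;1,-2)$, which span a copy of $E_8$. The complement of this $E_8$ is isomorphic to $L_2$, so $g\in R(L)$. The normal subgroup $R(L)\cap\Aut(\Lambda)$ is therefore not central, and equals $\Aut(\Lambda)$.
\end{proof}

\begin{heading}The nine reflections\end{heading}
The $M_{444}$ diagram of \cite[3.1]{B1} consists of ten roots $a,b_s,c_s,d_s$ ($s=1,2,3$) of $3E_8\oplus H$. Up to a unit, $a=(0;1,*)$. The roots $c_s,d_s$ span the $s$-th $E_8$. We have $b_s=(\lambda_s;0,\pi)$, where $\abs\pi^2=2$ and $\lambda_s$ is a root that spans the $s$-th $E_8$ together with $c_s$. Consecutive roots in each chain $a,b_s,c_s,d_s$ have as inner product a Gaussian integer of norm 2. By \cite[Theorem 5.3 and the paragraph after it]{B1}, the reflections in these ten roots generate $R(L)$.

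\begin{theorem}\label{nine}
$\Aut(L)$ is generated by $\phi_a^j$ and the $i$-reflections in the eight roots $a$, $b_1$, $b_2$, $b_3$, $c_1$, $c_2$, $c_3$, $d_1$. No set of fewer than $2N+3$ reflections generates $\Aut(L_N)$, for any $N$. In particular nine is the minimum for $L$.
\end{theorem}
\begin{proof}
Let $G$ be the group generated. If $r,r'$ are consecutive roots, then $\phi^i_r\phi^i_{r'}(r)$ is a unit multiple of $r'$. Since $G$ contains all the reflections in $a$, it contains all those in the eight roots. By Lemma \ref{e8} it contains the automorphism group of the first $E_8$. For $\mu=\pm i,\pm j,\pm k$ we have
\[
\phi^\mu_{b_1}(\phi^\mu_{\lambda_1})^{-1}=T_{\lambda,\,-1+\pi\mu\pi^{-1}},\qquad\lambda=-\lambda_1(1-\mu)\bar\pi/2 .
\]
Here $\lambda$ is a root. Conjugating, we get $T_{\lambda,-1+\mu}$ for every root $\lambda$ of the first $E_8$ and all six $\mu$. So $G$ contains the translations along this $E_8$ and all $T_{0,z}$. Hence it contains the reflections in all roots $(0;1,*)$, and by \eqref{seps} it contains $S_\epsilon$.

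Let $s=2$ or $3$. The quotient of the $i$-reflections in $b_s$ and $S_\epsilon b_s=(\lambda_s;0,\epsilon\pi)$ is a translation by a unit multiple of $\lambda_s$, because $\epsilon-1$ is a unit. Conjugating by the reflections in $b_s$ and $c_s$ gives translations by all roots of the $s$-th $E_8$. Thus $\TT\subset G$. So $G$ contains the reflections in $\lambda_s$, and by Lemma \ref{e8} those in $d_s$. Basak's theorem and Proposition \ref{base} give $G=\Aut(L)$.

The lower bound uses a quadratic form, as does Humphries' bound for Dehn twists \cite{H}. On $L_N/L_N\pp=\FF_4^{2N+2}$, the reflection $\phi_r^\mu$ acts by $x\mapsto x+rc\,(r,x)$, where $c=(1-\mu)p/2\bmod\pp$. If $c\ne0$, this map preserves a quadratic form $Q$ with polar form $(\,,)$ exactly when $Q(r)=c^{-1}$.

Suppose at most $2N+2$ reflections generate $\Aut(L_N)$. The roots span $L_N$, so the group fixes no nonzero vector modulo $\pp$. The roots of the generators therefore form a basis modulo $\pp$. We can prescribe $Q$ on a basis, so all the generators preserve some $Q$. But $\phi_r^i$ and $\phi_r^j$ have different nonzero values of $c$, and cannot both preserve $Q$.
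\end{proof}

\section{Counting the extensions of a frame}

\begin{heading}Local densities\end{heading}
Let $F$ be a frame with nonsingular Gram matrix. For a new vector $x$, prescribe inner products in $\pp$ with the members of $F$, and an even norm. These data determine the norm $h$ of $x^\perp$. A \emph{solution} is a vector $x$ with these inner products and this norm such that $(F,x)$ is a frame.

The prescribed inner products define a coset $C_\ell$ of $F_\ell^\perp$, with its Haar probability measure. Let $\delta_\ell(F)$ be the density of the function $\ip xx/2\in\ZZ_\ell$ on $C_\ell$, at the prescribed value. Let $\delta^*_\ell(F)$ be the part of this density that comes from vectors extending the frame.

\begin{lemma}\label{local}
Let $c=c_\ell(F)\ge2$ and $\theta_\ell(c)=(\ell-1)/(\ell^{2c}-\ell)$. For any prescription,
\[
\delta_\ell(F)\le1+\theta_\ell(c),\qquad
\delta_\ell^*(F)\ge\begin{cases}1-4^{-c}&\ell=2,\\(1-\ell^{-2c})(1-\ell^{2-2c})&\ell\text{ odd}.\end{cases}
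\]
If the prescribed Gram matrix of $(F,x)$ is modular at 2, then $\delta_2^*(F)=1$.
\end{lemma}
\begin{proof}
Split off a modular sublattice $K\subset F_\ell^\perp$ of rank $c$, and fix the component of $x$ orthogonal to $K$. The real form of $K$ is even unimodular of rank $4c$. So its normalized Gauss sums for the primitive characters modulo $\ell^s$ have absolute value $\ell^{-2cs}$. The density is therefore at most $1+\sum_{s\ge1}\varphi(\ell^s)\ell^{-2cs}=1+\theta_\ell(c)$.

If the component of $x$ in $K$ is part of a basis of $K$, then $(F,x)$ is a frame. For odd $\ell$ this component is a pair of vectors in a symplectic lattice of rank $2c$, independent modulo $\ell$. Such pairs have a given product with density $1-\ell^{-2c}$ if the product is a unit, and $(1-\ell^{-2c})(1-\ell^{2-2c})$ otherwise.

Let $\ell=2$ and let $(F,x)$ be a frame. Then $\ip x{\cdot}$ maps $F_2^\perp$ onto $\pp_2$, so $\re\ip xw$ is odd for some $w\in F_2^\perp\pp$. Moving along $w\ZZ_2$ shows that half the norm is uniformly distributed on $x+F_2^\perp\pp$. So $\delta_2^*(F)$ is the measure of the set of $x\in C_2$ that extend the frame. This is at least $1-4^{-c}$. It is 1 if the Gram matrix of the alternating form on $(F,x)$ is nonsingular.
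\end{proof}

\begin{heading}Siegel's formula\end{heading}
Assume from now on that $h>0$, $c(F)\ge6$, and $F^\perp$ has rank $m\ge7$. Let $\Sigma$ be a compact region in the quadric of vectors of norm $h$ in $F^\perp\otimes\RR$. Give the quadric the measure $dx/d(\ip xx/2)$. For $g\in G_F(\QQ)\backslash G_F(\Ad)$, let $X(g)$ be the number of solutions $x$ in the lattice $g_fL_N$ with $g_\infty^{-1}x^\perp\in\Sigma$. Let $\EE$ denote the average over $g$.

We use Siegel's formula in Weil's form \cite{W1,W2}: the average number of linearly independent tuples with a given Gram matrix, subject to local conditions, is the product of the local densities. It holds because $G_F$ and the stabilizers of such tuples have Tamagawa number 1. This includes singular Gram matrices, for which the stabilizer has a unipotent radical. For single vectors it gives
\begin{equation}\label{first}
\EE X=V_F^{-1}\operatorname{vol}(\Sigma)\prod\nolimits_\ell\delta_\ell^*(F).
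\end{equation}
The product is at least $0.999$ by Lemma \ref{local}. In particular solutions exist in $L_N$ if $F^\perp$ is indefinite.

Now take two regions $\Sigma,\Sigma'$, with counts $X,X'$. Let $f$ be the probability density on $\HH$ of the inner product of independent uniform points of $\Sigma$ and $\Sigma'$. For solutions $x,x'$, the number $\beta=\ip{x^\perp}{x'^\perp}$ lies in $h+\pp$. The average number of pairs with independent projections and a given $\beta$ is
\begin{equation}\label{second}
\EE X\cdot\EE X'\cdot 2f(\beta)\prod\nolimits_\ell f_\ell(\beta),
\end{equation}
where $f_\ell$ is the corresponding $\ell$-adic density and 2 is the covolume of $\pp$. When $(F,x)$ is a frame, $\ip x{x'}$ is uniformly distributed on $\pp_\ell$ as $x'$ runs over $C_\ell$. Hence $f_\ell\le\delta_\ell(F,x)/\delta_\ell^*(F)$. If we count only the pairs for which $(F,x,x')$ is a frame, then $f_\ell=\delta^*_\ell(F,x)/\delta_\ell^*(F)$. In either case
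\[
\prod_\ell f_\ell\le 1+\eta,\qquad\text{where}\quad 1+\eta=\prod_\ell\frac{1+\theta_\ell(c_\ell(F,x))}{\delta_\ell^*(F)} .
\]
If $c(F)\ge c-2$ and $c(F,x)\ge c-4$, Lemma \ref{local} gives
\begin{equation}\label{eta}
\eta\le4.6\cdot10^{-3},\quad1.7\cdot10^{-5},\quad1.1\cdot10^{-6}\qquad\text{for } c=8,\ 12,\ 14\text{ respectively}.
\end{equation}

Put
\[
A(m,h)=(2m-1)!\,(\pi h)^{1-2m}.
\]
The sphere of norm $h$ in $\HH^m$ has measure $2\pi/A(m,h)$. Let $\zeta$ be the first coordinate of a uniform unit vector in $\HH^m$. It has density $\pi^{-2}(2m-1)(2m-2)(1-\abs\zeta^2)^{2m-3}$ on the unit ball.

\begin{lemma}\label{poisson}
If $m\ge7$ and $f$ is the density of $\varrho\zeta$, then the sum of $2f$ over any coset of $\pp$ differs from 1 by at most $7.1\,A(m,\varrho)$.
\end{lemma}
\begin{proof}
We have $\hat f(\xi)=A(m,\varrho)\abs\xi^{1-2m}J_{2m-1}(2\pi\varrho\abs\xi)$. Landau's bound $\abs{J_n}\le0.675\,n^{-1/3}$ \cite{La} gives $\abs{J_{2m-1}}<0.288$. Also $\sum_{0\ne\xi\in\cH}\abs\xi^{-13}<24.4$. Apply Poisson summation.
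\end{proof}

\begin{lemma}\label{variance}
Let $F^\perp$ be definite and let $X$ count all the solutions. Suppose $\eta\le0.1$. Let $u$ bound the number of solutions $x'$ with $x'^\perp\in x^\perp\HH$, for any solution $x$. Then
\[
\frac{\Var X}{(\EE X)^2}\le\eta+A(m,h)\Bigl(8+\frac{4uV_F}{25}\Bigr).
\]
One can always take $u=24$, and one can take $u=1$ if $h\notin\ZZ$.
\end{lemma}
\begin{proof}
By \eqref{second} and Lemma \ref{poisson}, $\EE X^2\le u\,\EE X+(1+\eta)(1+7.1A)(\EE X)^2$, where $A=A(m,h)$. By \eqref{first}, $1/\EE X\le4AV_F/25$. This proves the inequality.

If $x'^\perp=x^\perp v$, then the frames $(F,x)$ and $(F,x')$ span the same lattice, so $v\in\cH^*$. Moreover
\begin{equation}\label{prop}
x^\perp(1-v)=x-x'\ \text{ is a lattice vector}.
\end{equation}
Its inner product with $x$ gives $h(1-v)\in\pp$. For $v\ne1$ this forces $h\in\ZZ$.
\end{proof}

\section{Transitivity of the reflection group}

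\begin{heading}The six cases\label{cases}\end{heading}
Let $(W,y_0)$ be a positive definite frame. In this section projections are taken to $W^\perp$. Let $\nu$ be the norm of $y_0^\perp$, and put
\[
V=V_W,\qquad m=\rk W^\perp-2,\qquad c=c(W,y_0).
\]
Let $\cY$ be the set of $y$ such that $(W,y)$ is a frame with the Gram matrix of $(W,y_0)$. It is one orbit of $\Gamma_W$. Call two elements of $\cY$ \emph{equivalent} if they lie in one orbit of $R_W$. We shall prove that all are equivalent in each of the following cases. The last four columns are explained in the proof of Lemma \ref{chain}.
\[
\begin{array}{c|cccc|cccc}
&\nu&m&V&c&\eta\le&E\le&t&x_t^2\le\\\hline
\mathrm A&1&7,\,9&2&\ge8&3\cdot10^{-4}&2.1\cdot10^{-4}&5&156\\
\mathrm B&2&8,\,10&1&\ge8&9\cdot10^{-4}&10^{-5}&4&64\\
\mathrm C&1&11,\dots,13&\le8&\ge12&1.7\cdot10^{-5}&2.4\cdot10^{-5}&7&777\\
\mathrm D&2&12,\dots,32&\le4&\ge12&1.7\cdot10^{-5}&10^{-5}&6&356\\
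\mathrm E&3/2&15,\dots,29&8&\ge14&1.1\cdot10^{-6}&10^{-5}&9&3440\\
\mathrm F&4/3&14,\dots,28&9&\ge14&1.1\cdot10^{-6}&10^{-5}&10&7080
\end{array}
\]

Let $\beta\in\nu+\pp$ and suppose $\Delta=\abs\beta^2-\nu^2$ is positive. A \emph{$\beta$-pair} is a pair $y,y'\in\cY$ such that $(W,y,y')$ is a frame and $\ip{y^\perp}{y'^\perp}=\beta$. The complement of this frame is definite, of rank $m$ and covolume $V\Delta^2/4$. Let $P(\beta)$ be the probability that a random $\beta$-pair is inequivalent. Clearly $P(\bar\beta)=P(\beta)$.

\begin{lemma}\label{seed}
If $z\in\im\pp$ has norm 2, then $P(\nu+z)=0$.
\end{lemma}
\begin{proof}
For such a pair, $v=y'-y$ lies in $W^\perp$, has norm zero, and satisfies $\ip vy=-z$. Since $(W,v)$ is a frame, some $v'\in W^\perp$ has $\ip v{v'}=p$. Adding a multiple of $v$ makes $v'$ null. So $v$ and $v'$ span a hyperbolic cell in $W^\perp$. The map $x\mapsto x+vz\ip vx/2$ is a translation $T_{0,*}$ of this cell, so it lies in $R_W$ by Lemma \ref{heis}. It sends $y$ to $y'$.
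\end{proof}

\begin{heading}Triangles\end{heading}
A \emph{triangle} of type $(\beta',\beta'';\beta)$ is a frame $(W,y,x,y')$ in which $(y,x)$ is a $\beta'$-pair, $(x,y')$ is a $\beta''$-pair and $(y,y')$ is a $\beta$-pair. The Gram matrix of the three projections has determinant $-\Theta$, where
\begin{equation}\label{theta}
\Theta=\nu\Delta+\nu\bigl(\abs{\beta'}^2+\abs{\beta''}^2\bigr)-2\re(\beta'\beta''\bar\beta).
\end{equation}
Assume $\Theta>0$. The frame has covolume $V\Theta^2/8$. The number of ways to complete a random $\beta$-pair to a triangle is a variable $X$ as in Lemma \ref{variance}, with $h=\Theta/\Delta$. So its relative variance is at most
\begin{equation}\label{var}
\eta+A(m,\Theta/\Delta)\bigl(8+uV\Delta^2/25\bigr).
\end{equation}
The same holds for the other two sides, with $\Delta'=\abs{\beta'}^2-\nu^2$ or $\Delta''=\abs{\beta''}^2-\nu^2$ in place of $\Delta$. By \eqref{crank}, the bounds \eqref{eta} apply to all three sides.

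\begin{lemma}\label{triangle}
If the three relative variances are at most $\sigma^2$, then
\[
P(\beta)-\sigma\sqrt{P(\beta)}\le P(\beta')+\sigma\sqrt{P(\beta')}+P(\beta'')+\sigma\sqrt{P(\beta'')} .
\]
\end{lemma}
\begin{proof}
Let $B$ be the event that a $\beta$-pair is inequivalent. By counting orbits with their weights, the $\beta$-side of a random triangle is inequivalent with probability $\EE(X1_B)/\EE X$. By the Cauchy--Schwarz inequality this differs from $P(\beta)$ by at most $\sigma\sqrt{P(\beta)}$. The same holds for the other sides. If one side of a triangle is inequivalent, then so is another.
\end{proof}

\begin{lemma}\label{chain}
In all six cases, $P(\nu-1+55\mu)\le0.1$ for $\mu=\pm i,\pm j,\pm k$.
\end{lemma}
\begin{proof}
Put $\beta_0=\nu+i+j$. The first line of each entry below lists $\beta_s-\nu$ for $s=1,\dots,t$. In step $s$ we use triangles of type $(\beta_{s-1},\bar\beta_{s-1};\beta_s)$. In the starred steps we use type $(\beta_{s-1},\beta_{s-1};\beta_s)$ instead. The second line lists the unreduced fractions $\Theta_s/\Delta_s$ computed from \eqref{theta}; in case F it lists $3\Theta_s/3\Delta_s$.
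{\small
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|l}
\mathrm A&(-2i-j-k)^*,\ -5+i,\ -9+i,\ -13+11i,\ (-1+55i)^*\\
&\frac{26}{6},\ \frac{86}{16},\ \frac{370}{64},\ \frac{1954}{264},\ \frac{32594}{3024}\\\hline
\mathrm B&-7+i,\ -13+i,\ -15+13i,\ (-1+55i)^*\\
&\frac{128}{22},\ \frac{912}{118},\ \frac{4328}{334},\ \frac{44576}{3022}\\\hline
\mathrm C&-3+i,\ (-3+2i+j)^*,\ -5+i,\ -7+i,\ -13+i,\ -15+13i,\ (-1+55i)^*\\
&\frac{22}{4},\ \frac{46}{8},\ \frac{106}{16},\ \frac{274}{36},\ \frac{1106}{144},\ \frac{4714}{364},\ \frac{43794}{3024}\\\hline
\mathrm D&-5+i,\ -6+i+j,\ -8,\ -12,\ -15+13i,\ (-1+55i)^*\\
&\frac{72}{6},\ \frac{148}{14},\ \frac{352}{32},\ \frac{1056}{96},\ \frac{3668}{334},\ \frac{44576}{3022}\\\hline
\mathrm E&-4,\ -4+i+j,\ -4+2i,\ \text{then the six terms of D}\\
&\frac{40}{4},\ \frac{59}{6},\ \frac{78}{8},\ \frac{119}{11},\ \frac{189}{20},\ \frac{416}{40},\ \frac{1176}{108},\ \frac{3831}{349},\ \frac{44185}{3023}\\\hline
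\mathrm F&(-1-2i-j)^*,\ \text{then the nine terms of E}\\
&\frac{92}{10},\ \frac{144}{16},\ \frac{200}{22},\ \frac{256}{28},\ \frac{384}{38},\ \frac{608}{66},\ \frac{1312}{128},\ \frac{3648}{336},\ \frac{11656}{1062},\ \frac{132164}{9070}
\end{array}
\]
}

\emph{The bound for $\eta$.} In cases C to F it is \eqref{eta}. In case A the covolume $(\Theta_s/2)^2$ of the triangle is prime to 6. So the triangle has $c_2=c_3=m-1\ge6$, and $\delta_2^*=1$ for each side. In case B the covolume $(\Delta_s/2)^2$ of the $\beta_s$-pair is odd, so the triangle has $c_2\ge m-2\ge6$. With these improvements, Lemma \ref{local} gives the values of $\eta$ in \ref{cases}, for all three sides.

\emph{The bound $E$.} Let $E$ be the largest value of the second term of \eqref{var} for the side $\beta_s$, over all $s$ and $m$. We take $u=24$ when $\Theta_s/\Delta_s$ is an integer and $u=1$ otherwise, with one exception. In step 2 of case F, the projection of $x$ orthogonal to $(W,y,y')$ contains $y'$ with coefficient $\frac34\beta_1$, of norm $23/8$. So \eqref{prop} forces $v=1$, and we take $u=1$.

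Since $A(m,h)$ is log-convex in $m$, only the two extreme values of $m$ need to be evaluated. The maxima are as follows, rounded up.
\[
\begin{array}{c|cccccc}
&\mathrm A&\mathrm B&\mathrm C&\mathrm D&\mathrm E&\mathrm F\\\hline
(s,m)&(1,9)&(1,8)&(1,13)&(4,32)&(5,29)&(6,28)\\
10^6E&205&4.3&23.5&8.3&6.4&9.6
\end{array}
\]
For $s\ge2$ we have $\Delta_s\ge\frac54\Delta_{s-1}$, so $24(\Delta_{s-1}/\Delta_s)^{2m+1}<1$. Hence the second term of \eqref{var} for the other two sides is also at most $E$, even with $u=24$. For $s=1$ those sides are always equivalent, by Lemma \ref{seed}, and their variance is not needed.

\emph{Conclusion.} Put $\sigma^2=\eta+E$. Define $x_0=0$, and let $x_s\ge1$ solve $x_s^2-x_s=2(x_{s-1}^2+x_{s-1})$. Lemma \ref{triangle} gives $P(\beta_s)\le x_s^2\sigma^2$ by induction. The values in \ref{cases} show that $x_t^2\sigma^2<0.1$ in every case. This proves the lemma for $\mu=i$. For the other $\mu$, conjugate all the $\beta_s$ by a unit of $\cH$, which changes none of the estimates.
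\end{proof}

\begin{lemma}\label{all}
In all six cases, $P(\beta)\le0.32$ whenever $9\le\abs\beta\le183$.
\end{lemma}
\begin{proof}
Take $\beta'=\kappa+55\mu'$ and $\beta''=\kappa+55\mu''$, where $\kappa=\nu-1\in[0,1]$ and $\mu',\mu''\in\{\pm i,\pm j,\pm k\}$. The products $\mu'\mu''$ exhaust $Q_8$, so we can arrange $\re(\mu'\mu''\bar\beta)\le-\abs\beta/2$. Changing both signs if necessary, we also have $\re((\mu'+\mu'')\bar\beta)\le0$. Then \eqref{theta} gives
\[
\Theta\ge\nu\Delta+2\nu\cdot55^2+(55^2-2)\abs\beta\ge55^2(\abs\beta+2\nu).
\]
So $\Theta/\Delta\ge55^2/183>16.5$. Also $\Delta'=\Delta''<55^2$, so $\Theta/\Delta'\ge9+2\nu$. In all six cases
\[
A(m,16.5)\le A(7,16.5)<3.3\cdot10^{-13},\qquad A(m,9+2\nu)\le A(7,11)<6.3\cdot10^{-11}.
\]
With $u=24$, $V\le9$ and $\eta\le4.6\cdot10^{-3}$, the bound \eqref{var} is less than $0.01$ for each side. Lemmas \ref{triangle} and \ref{chain} now give $P(\beta)-0.1\sqrt{P(\beta)}\le0.264$. Hence $P(\beta)\le0.32$.
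\end{proof}

\begin{heading}The spectral gap\end{heading}
Normalize the distance on $\HH H^n$ so that $\cosh d=\abs{\ip o{o'}}$ for vectors $o,o'$ of norm $-1$. The spherical functions of $Sp(n,1)$ are
\[
\varphi_s(d)={}_2F_1\bigl(\tfrac{2n+1+s}2,\tfrac{2n+1-s}2;2n;-\sinh^2d\bigr).
\]
Let $n\ge2$. Kostant \cite{K} proved that the nonconstant positive definite ones are those with $s$ imaginary or $s\in[1-2n,2n-1]$. They are all bounded in absolute value by $\varphi_{2n-1}(d)=\cosh^{-2}d$. Now take any unitary representation without invariant vectors, and a vector $\Phi$ fixed by the stabilizer of a point. Decomposing into irreducibles gives
\begin{equation}\label{gap}
\abs{(g\Phi,\Phi)}\le\|\Phi\|^2/\cosh^2d,
\end{equation}
where $d$ is the distance by which $g$ moves that point.

\begin{proposition}\label{step}
In all six cases $R_W$ is transitive on $\cY$. Hence $\Gamma_W=R_W\,\Gamma_{(W,y_0)}$.
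\end{proposition}
\begin{proof}
Put $n=m+1\ge8$, so that $G=G_W(\RR)$ is $Sp(n,1)$. By strong approximation, the average $\EE$ for the frame $W$ is the average over $\Gamma_W\backslash G$. Choose $o,o'\in W^\perp\otimes\RR$ of norm $-1$ with $\ip o{o'}=-2$. Write a vector of norm $\nu$ as $y^++o\alpha$ with $y^+\perp o$, so that $\abs{y^+}^2=\nu+\abs\alpha^2$. Let $\Sigma$ be the region $24\le\abs{y^+}^2\le25$. Define $\Sigma'$ in the same way from $o'$.

Let $X(g)$ count the $y\in\cY$ with $g^{-1}y^\perp\in\Sigma$, and put $M=\EE X$. Since $A(n,24)<10^{-15}$, formula \eqref{first} gives $M>10^{10}$. Let $I$ be the average number of equivalent pairs $y,y'\in\cY$ with $g^{-1}y^\perp\in\Sigma$ and $g^{-1}y'^\perp\in\Sigma'$. We bound $I$ in two ways.

Both bounds use the following description of inner products. Fix a vector $y''+o\alpha'$ of norm $\nu$ with $y''\perp o$. Its inner product with a uniform point of $\Sigma$ having a given $\alpha$ is distributed as
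\begin{equation}\label{law}
\varrho\zeta-\bar\alpha\alpha',\qquad\varrho^2=(\nu+\abs\alpha^2)(\nu+\abs{\alpha'}^2),
\end{equation}
where $\zeta$ is the first coordinate of a uniform unit vector in $\HH^n$.

\emph{Upper bound.} For two points of $\Sigma$ we have $\varrho\ge24$. So \eqref{second} and Lemma \ref{poisson} give $\EE X^2\le1.001M^2$, as in Lemma \ref{variance}; here $c(W)\ge c\ge8$.

Let $\Omega$ be the set of equivalence classes. The group $\Gamma_W$ permutes it transitively. Let $\Phi(g)\in\ell^2(\Omega)$ record how many of the vectors counted by $X(g)$ lie in each class. Then $\Phi(\gamma g)=\gamma\Phi(g)$ for $\gamma\in\Gamma_W$. So $\Phi$ is a vector in the unitary representation of $G$ induced from $\ell^2(\Omega)$, and it is fixed by the stabilizer of $o\HH$. We have $\|\Phi\|^2\le\EE X^2$. The $G$-invariant component of $\Phi$ has squared norm $M^2/\abs\Omega$, which is zero if $\Omega$ is infinite. The number $I$ is a matrix coefficient of $\Phi$ with $\cosh d=2$. If $\abs\Omega\ge2$, then \eqref{gap} gives
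\[
I\le\frac{M^2}{\abs\Omega}+\frac14\Bigl(1.001M^2-\frac{M^2}{\abs\Omega}\Bigr)<0.63M^2 .
\]

\emph{Lower bound.} Fix $\beta$ with $\abs\beta\ge9$. By \eqref{second} and Lemma \ref{local}, the average number of $\beta$-pairs that $g^{-1}$ moves into $\Sigma\times\Sigma'$ is at least $0.999M^2\cdot2f(\beta)$. Unfold this average. The group $G$ is transitive on the real pairs with the given Gram matrix, so each $\Gamma_W$-orbit contributes in proportion to the inverse order of its stabilizer. The equivalent pairs therefore make up the fraction $1-P(\beta)$ of it.

On $\Sigma$ we have $\abs{y^+}^2+\abs\alpha^2\le49$. Replacing $o$ by $o'$ changes lengths for this definite form by a factor of at most $e^d=2+\sqrt3$. So $f$ vanishes for $\abs\beta>183$. By Lemma \ref{all},
\begin{equation}\label{lower}
I\ge0.68\cdot0.999\,M^2\sum\nolimits_{\abs\beta\ge9}2f(\beta),
\end{equation}
where the sum is over $\beta\in\nu+\pp$.

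Take a uniform point of $\Sigma'$. Let $\alpha_0$ be its coordinate along $o'$ and $\alpha'$ its coordinate along $o$. Then $\abs{\alpha'}\ge2\abs{\alpha_0}-5\sqrt3\,\max(\tau,0)$, where $\tau$ is one real coordinate of a uniform unit vector in $\RR^{4n}$. The usual bound for spherical caps shows that $\tau>\frac12$ has probability at most $e^{-n/2}<0.019$. Since $\abs{\alpha_0}\ge\sqrt{22}$, we have $\abs{\alpha'}\ge\abs{\alpha_0}$ with probability at least $0.981$.

Fix such a point, and fix $\alpha$. In \eqref{law} we then have $\varrho\ge24$ and $\abs{\alpha\alpha'}\ge\frac{22}{24}\varrho$. So $\abs\beta<9$ forces $\abs\zeta\ge\frac{13}{24}$. Since $\pp$ has covering radius 1, twice the number of $\beta$ with $\abs\beta<9$ is at most the volume $\pi^2\,10^4/2$ of a ball of radius 10. These $\beta$ contribute at most
\[
\frac{(2n-1)(2n-2)}2\Bigl(\frac{10}{24}\Bigr)^4\Bigl(1-\frac{13^2}{24^2}\Bigr)^{2n-3}<0.0347
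\]
to the lattice sum of twice the conditional density. By Lemma \ref{poisson} the remaining $\beta$ contribute at least $0.965$. So the sum in \eqref{lower} is at least $0.981\cdot0.965$, and $I>0.64M^2$.

Comparing the two bounds gives $\abs\Omega=1$.
\end{proof}

\section{The reflection groups of the lattices $L_N$}

\begin{heading}A frame with small Gram--Schmidt norms\label{flag}\end{heading}
Let $4\le N\le16$. We construct a frame $w_1,w_2,\dots$ of $L_N$ whose Gram--Schmidt norms are
\[
2,\ 1\quad\text{if } N\le7,\qquad\qquad
2,\ 2,\ 2,\ \underbrace{\tfrac32,\ \tfrac43,\ \dots,\ \tfrac32,\ \tfrac43}_{N-8\text{ pairs}},\ 1,\ 1,\ 1\quad\text{if }N\ge8 .
\]
Put $W_s=(w_1,\dots,w_s)$. Starting from the empty frame $W_0$, the covolumes are $1,2,1$ in the first case and $1,2,4,8,9,8,\dots,9,8,4,2,1$ in the second. By \eqref{first} any prescription for the next vector can be realized, so it suffices to give the inner products.

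Let $w_1$ be a root. If $N\le7$, let $w_2$ be a root with $\ip{w_1}{w_2}=p$. If $N\ge8$, let $w_2$ be a root orthogonal to $w_1$, and let $w_3$ have norm 4 and $\ip{w_1}{w_3}=\ip{w_2}{w_3}=p$. If $N\ge9$, let $w_4$ have norm 4 and $\ip{w_s}{w_4}=p,\,0,\,i+j$ for $s=1,2,3$. Its Gram--Schmidt norm is $4-1-\frac32=\frac32$.

Suppose the last Gram--Schmidt norm is $\nu$. Take the next vector of norm $a$, with inner product $b$ with the last vector and orthogonal to the others. Its Gram--Schmidt norm is $a-\abs b^2/\nu$. The choices $a=\abs b^2=4,\,6,\,4,\,2$ give the passages $\frac32\to\frac43$, $\frac43\to\frac32$, $\frac43\to1$ and $2\to1$ respectively.

It remains to treat the last two steps for $N\ge8$, where the covolume is 4 or 2. Split a maximal modular sublattice off the 2-adic span of $W_s$. The rest is nonzero and has inner products in $2\cH_2$. It contains a vector $r$ of norm $2$ modulo $4$. Otherwise its inner products would lie in $2\pp_2$, and the covolume would be divisible by 8. The vector $rp^{-1}$ lies in the dual of the real form and has odd norm. Since the covolume is a power of 2, the dual of the span of $W_s$ contains a vector of odd integer norm $a-1$. Prescribe this vector as the projection of $w_{s+1}$ to the span, and give $w_{s+1}$ norm $a$.

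The step from $W_s$ to $W_{s+1}$ has $m=2N-s$, and it falls under one of the cases of \ref{cases}.
\begin{itemize}
\item For $N=4,5$ the two steps are B and A. For $N=6,7$ they are D and C.
\item For $N\ge8$ the first three steps are D, with $14\le m\le32$. Then E and F alternate, down to $m=15$ and $m=14$. The last three steps are C, with $m=13,12,11$.
\end{itemize}
The required bound on $c$ comes from \eqref{crank} in the form $c_\ell(W_{s+1})\ge m+1-v_\ell(V_{W_{s+1}})$. The only exception is case F at $\ell=2$. There $V_{W_s}=9$ is odd, so $c_2(W_{s+1})\ge c_2(W_s)-2=m\ge14$.

\begin{theorem}\label{main}
For $0\le N\le16$ the group $\Aut(L_N)$ is generated by reflections. For $4\le N\le16$ the stabilizer of a root is generated by the reflections it contains. Consequently $\HH H^n$ admits a discrete reflection group of finite covolume for every $n$ with $7\le n\le33$.
\end{theorem}
\begin{proof}
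We use induction on $N$, starting from Proposition \ref{base}. Let $W_t$ be the whole frame of \ref{flag}. It has covolume 1, so it spans a modular sublattice. Its complement is isomorphic to $L_{N-1}$ if $N\le7$, and to $L_5$ if $N\ge8$. By induction $\Gamma_{W_t}=R_{W_t}$. Proposition \ref{step} gives $\Gamma_{W_s}=R_{W_s}\Gamma_{W_{s+1}}$ for each $s<t$. Since $R_{W_{s+1}}\subset R_{W_s}$, descending induction gives $\Gamma_{W_s}=R_{W_s}$ for all $s$. The cases $s=0$ and $s=1$ are the first two claims. These two groups are arithmetic lattices acting on $\HH H^{2N+1}$ and $\HH H^{2N}$.
\end{proof}

\begin{heading}Remarks\end{heading}
1. We do not know whether $R(L_N)$ has finite index in $\Aut(L_N)$ for all $N$, and we do not claim that 16 is optimal. The estimates above first fail in case F, where $A(30,9)$ is too large. Other frames may extend the range. But $A(m,h)$ grows factorially in $m$ for fixed $h$, and we do not see how this method could reach all $N$.

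2. The lower bound of $2N+3$ reflections in Theorem \ref{nine} holds for every $N$. We do not know whether it is attained for $4\le N\le16$. The proof of Theorem \ref{main} gives no explicit generators in that range.

3. The generating set in Theorem \ref{nine} rests on the theorem of \cite{B1}, whose proof uses a computer. Proposition \ref{base} and Theorem \ref{main} do not use that theorem. Their numerical input is the evaluation of the explicit formulas in Sections 4 and 5.

\end{document}
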